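\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{array}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathsf O}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\U}{\mathsf U}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{The range of diameters of orbit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every large composite number $N$, we show that the least positive
diameter of a quotient of the unit sphere $S^{N-1}$ by a compact group is
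exactly $\arccos(1/\sqrt p)$, where $p$ is the least prime factor of $N$.
We find all the diameters that occur below $\pi/2-CN^{-1/4}$, together
with the groups realizing them. We also estimate the diameter of every
orbit space from both sides, and extend Green's theorem on the width of
orbits from finite to compact groups.
\end{abstract}

\maketitle

Let $K$ be a closed subgroup of $\OO(N)$, $N\geq2$, and give
$X=S^{N-1}/K$ the metric that measures distances between orbits in the
unit sphere. Gorodski and Saturnino~\cite{GS}, following the range
problem of Grove and Markvorsen~\cite{GM}, asked for the smallest
possible size of $X$. We address the full question:
\begin{quote}
\emph{For a given $N$, which numbers occur as the diameter of $X$?}
\end{quote}
The first lower bounds are due to McGowan~\cite{McG} for free actions and
to Greenwald~\cite{Gw} in each fixed dimension, and the optimal bound for
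$N=4$ is found in~\cite{DGMS}. In~\cite{GS} the curvature of the orbit of
a highest weight vector is bounded. With this as one ingredient,
Gorodski, Lange, Lytchak and Mendes~\cite{GLLM} proved that nontransitive
actions with $N\geq3$ satisfy $\diam X\geq\epsilon$ for an unspecified
universal $\epsilon>0$; see~\cite{GR,CDZ} for related gap theorems. For
finite $K$, Green~\cite{Gn} proved $\diam X\geq\pi/2-C/\sqrt{\log N}$.
These results do not identify the minimum in high dimensions. It turns
out to depend on the arithmetic of $N$. Throughout, $C$ stands for a
positive absolute constant which may change at each occurrence.

\begin{thm}\label{least}
Let $N$ be sufficiently large. If $N$ is composite and $p$ is its least
prime factor, then
\[ \min\{\,\diam(S^{N-1}/K)\;|\;K\mbox{ nontransitive}\,\}
=\arccos\frac1{\sqrt p}. \]
If $N$ is prime, the cosine of the infimum lies between $N^{-1/2}$ and
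$CN^{-1/2}\log N$.
\end{thm}

Thus the answer is $\pi/4$ for every large even $N$, and it comes
arbitrarily close to $\pi/2$ for suitable odd $N$. Behind this is the
fact that diameters are quantized.

\begin{thm}\label{range}
There is an absolute constant $C_0$ with the following property. If
$\diam X=\arccos(1/\sqrt\kappa)$ and $N\geq C_0\kappa^2$, then $\kappa$
is an integer dividing~$N$. More precisely, $\kappa=sk$, where $\R^N$ is
the orthogonal sum of $s$ copies of the space of $d\times k$ matrices
over $\R$, $\C$ or $\Q$, $d>k$, and $K$ has a normal subgroup
$\SO(d)^s$, $\SU(d)^s$ or $\Sp(d)^s$, respectively, acting by left
multiplication. Conversely, $\arccos(1/\sqrt m)$ occurs as a diameter for
every divisor $m$ of $N$.
\end{thm}

This determines the range of the diameter up to
$\arccos((C_0/N)^{1/4})$. The description of $K$ fails beyond a threshold
of this order: for $\OO(2m)$ acting on $\Lambda^2\R^{2m}$ we have
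$\kappa=m$ and $N=2m^2-m$.

To treat the remaining actions, let $h$ be the largest dual Coxeter
number of a simple factor of the identity component $K^0$, as listed in
Table~1, and put $h=1$ if $K^0$ is abelian.
\[\begin{array}{|c|c|c|c|c|c|c|c|c|}
\hline
A_r & B_r & C_r & D_r & G_2 & F_4 & E_6 & E_7 & E_8 \\
\hline
r+1 & 2r-1 & r+1 & 2r-2 & 4 & 9 & 12 & 18 & 30\\
\hline
\end{array}\]
\begin{center}\textsc{Table~1}\end{center}
Up to logarithmic factors, the two integers $h$ and $N$ determine the
distance from $\diam X$ to $\pi/2$.

\begin{thm}\label{every}
If $K$ is irreducible and contains $-1$, then
\[ \frac1{2\log N}\cdot\frac hN\;\leq\;\cos^2(\diam X)\;\leq\;
C\log^2N\cdot\frac hN. \]
The second inequality holds for every irreducible $K$.
\end{thm}

Our last result concerns the radius $r_x=\max_y d(x,y)$ at an arbitrary
point $x\in X$. For finite $K$ it is Green's theorem~\cite{Gn}, whose
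examples show that the rate for $r_x$ is optimal.

\begin{thm}\label{radius}
Let $q=\dim X\geq2$. For any points $x_1,\ldots,x_k\in X$ there is
$y\in X$ with $d(x_i,y)\geq\pi/2-C\sqrt{k/\log q}$ for all $i$. In
particular, $r_x\geq\pi/2-C/\sqrt{\log q}$ for every $x\in X$.
\end{thm}

This is a pointwise form of~\cite[Conjecture~C]{DGMS}, which concerns
only the diameter. Applied repeatedly, it shows that all the extents
of~\cite{GM} are at least $\pi/2-o(1)$ as $q\to\infty$.

As in~\cite{GS}, the main object is the orbit of a highest weight vector.
We measure it by its Hilbert function instead of its curvature, using an
inequality of Barvinok~\cite{Ba}. For disconnected $K$, the vector is
chosen so that its projective orbit has few components. This step, and
Green's theorem, rely on the classification of finite simple groups. We
have not computed the constants.

\section{Preliminaries}

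\subsection{Geometric remarks}

Write $V=\R^N$. For unit vectors $v$, $w$ we have
\[ \cos d(Kv,Kw)=\max_{g\in K}\ip{gv}w. \]
If $K$ is reducible, then $\diam X\geq\pi/2$. Except in
Section~\ref{arbitrary} and in the proof of Theorem~\ref{radius}, we
assume that $K$ is irreducible. Then Schur's lemma gives
\begin{equation}\label{schur}
\int_K\ip{gv}w^2\,dg=\frac{|v|^2|w|^2}N.
\end{equation}
Since $\ip{gv}w$ has mean zero, $\diam X<\pi/2$, and we can define
\[ \kappa=1/\cos^2(\diam X)\geq1. \]
So $\kappa\geq a$ if and only if there are unit vectors $v$, $w$ with
$\ip{gv}w\leq1/\sqrt a$ for all $g\in K$.

Let $\F$ be $\R$, $\C$ or $\Q$ and put $e=\dim_\R\F$. Matrices over $\F$
carry the inner product $\operatorname{Re}\operatorname{tr}(x^*y)$. If
$x$ has singular values $\sigma_1\geq\sigma_2\geq\cdots$, and $y$ is a
unit matrix of rank $r$ whose nonzero singular values are equal, then
\begin{equation}\label{fan}
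|\ip xy|\leq r^{-1/2}(\sigma_1+\cdots+\sigma_r).
\end{equation}
For complex matrices this also holds for the Hermitian product.

Let $L$ be a closed normal subgroup of $K$. The group $K$ permutes the
isotypic components $V_1,\ldots,V_s$ of $L$ transitively. Each $V_i$ is a
sum of $k$ copies of an irreducible module with endomorphism algebra $\F$
and dimension $u$ over $\F$. We identify $V_i$ isometrically with the
$u\times k$ matrices over $\F$, with $L$ acting by left multiplication.
The following is a quantitative form of an argument
in~\cite[\S3]{GLLM}.

\begin{lem}\label{normal}
We have $N=esuk$ and $\kappa\geq s\min\{u,k\}$.
\end{lem}

\Pf The irreducible $L$-submodules of $V_i$ are the spaces
$\{ab\,|\,a\in\F^u\}$, where $b$ is a nonzero row vector. Hence $K$
preserves the set of rank one matrices lying in some $V_i$. Let $v$ be a
unit vector in this set. Let each of the $s$ components of $w$ have
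$t=\min\{u,k\}$ singular values equal to $1/\sqrt{st}$. Then $|w|=1$ and
$\ip{gv}w\leq1/\sqrt{st}$ by~(\ref{fan}). \EPf

For a unit vector $v\in V\otimes\C$, put
\[ H_j(v)=\dim\operatorname{span}_\C\{\,(gv)^{\otimes j}\;|\;g\in K\,\}. \]

\begin{lem}\label{hilbert}
For every $j\geq1$ we have $1/\kappa\leq2j\,H_j(v)^{1/j}/N$.
\end{lem}

\Pf The functions $g\mapsto\ip{(gv)^{\otimes j}}\xi$ form a left
invariant subspace of $L^2(K)$ of dimension $H_j(v)$. If $(f_i)$ is an
orthonormal basis of it, then $\sum|f_i|^2$ is left invariant, hence
equal to $H_j(v)$. The Cauchy--Schwarz inequality gives Barvinok's
estimate~\cite{Ba}
\[ \max_{g}|\ip{gv}w|^{2j}\leq H_j(v)\int_K|\ip{gv}w|^{2j}\,dg. \]
Let $w$ be uniformly distributed on $S^{N-1}$. For a real unit vector
$z$, the mean of $\ip zw^{2j}$ is
\[ \frac{1\cdot3\cdots(2j-1)}{N(N+2)\cdots(N+2j-2)}\leq(j/N)^j. \]
By the triangle inequality in $L^j$, the same bound holds for the mean of
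$|\ip zw|^{2j}$ when $z$ is a complex unit vector. So some $w\in S^{N-1}$
satisfies $\max_g|\ip{gv}w|^2\leq jH_j(v)^{1/j}/N$. Finally, replace $v$
by its real or imaginary part, whichever has squared norm at least $1/2$.
\EPf

\subsection{Algebraic remarks}

On each simple Lie algebra we use the invariant inner product for which
long roots have squared length $2$. Let $\rho$ be half the sum of the
positive roots. The irreducible module with highest weight $\lambda$ has
dimension
\begin{equation}\label{weyl}
D(\lambda)=\prod_{\alpha>0}\left(1+\frac{\ip\lambda\alpha}{\ip\rho\alpha}\right).
\end{equation}
On a simple factor with dual Coxeter number $h'$ we have the standard
relations
\begin{equation}\label{roots}
\ip\rho\alpha\leq h',\qquad
\ip\lambda\alpha=0\ \mbox{ or }\ \ip\lambda\alpha\geq\tfrac13,\qquad
\sum_{\alpha>0}\ip\lambda\alpha^2=h'|\lambda|^2.
\end{equation}

Consider a group locally isomorphic to $\SO(d)$, $\SU(d)$ or $\Sp(d)$.
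Its dual Coxeter number is $d-2$, $d$ or $d+1$. We call its defining
complex module and the dual of that module \emph{standard}. A nontrivial
irreducible summand of the tensor product of two standard modules is
called \emph{quadratic}. For large $d$, a quadratic module has dimension
at least $d^2/3$, and its highest weight vector is a sum of at most two
decomposable tensors. The next fact is well known.

\begin{lem}\label{small}
For large $d$, every nontrivial irreducible complex module of dimension
at most $d^{5/2}$ is standard or quadratic.
\end{lem}

\Pf Write weights in the usual coordinates $(\mu_1,\ldots,\mu_r)$, where
$r\geq\lfloor d/2\rfloor$; for $\SU(d)$ these are taken modulo
$(1,\ldots,1)$. A vector in which no value occurs more than $r-3$ times
has at least $\binom r3>d^{5/2}$ distinct permutations. So every weight
has $r-2$ equal coordinates. For $\SU(d)$ we normalize their value to
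zero. In the other cases the value must be zero, as we see by changing
the signs of four of these coordinates.

If $\pm\mu_i\geq2$ and $\mu_l=0$, then
$\mu\mp(\varepsilon_i-\varepsilon_l)$ is again a weight. If
$\sum|\mu_i|\geq3$, one or two such steps lead to a weight with exactly
three nonzero coordinates, which is impossible. Hence the highest weight
has integer coordinates with $\sum|\lambda_i|\leq2$, as claimed. \EPf

Given an integer $u$, call a simple group \emph{large for $u$} if its
dual Coxeter number is at least $u^{9/20}$. When $u$ is big enough, such
a group is classical and $u\leq d^{5/2}$. Since $3\cdot\frac9{20}>1$,
Lemma~\ref{small} implies the following.

\begin{lem}\label{large}
Let $u$ be big enough, and let $L$ be a product of simple groups that are
large for $u$. A nontrivial irreducible complex $L$-module of dimension
at most $u$ is a standard or quadratic module of one factor, or the
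tensor product of standard modules of two factors. \hfill$\square$
\end{lem}

\section{Small orbits of finite groups}

\begin{lem}\label{alt}
Every projective unitary action of the alternating group $A_l$ on
$\C P^{m-1}$ has an orbit with at most $9!\,l^{5\log_2m}$ points.
\end{lem}

\Pf We use induction on $l$. We may assume that $l\geq10$ and that the
action is nontrivial, hence faithful. Consider the preimages in $\SU(m)$
of the commuting subgroups $A_{l-5}$ and $A_5$. Their commutator defines
a bimultiplicative map to the scalars, which is trivial because $A_5$ is
perfect. So the preimages commute. The second one is nonabelian, so their
product has an irreducible submodule $U'\otimes U''$ with
$\dim U''\geq2$. Therefore $A_{l-5}$ preserves a projective subspace
isomorphic to $P(U')$, with $\dim U'\leq m/2$. Apply the induction
hypothesis to it, and use $|A_l:A_{l-5}|\leq l^5$. \EPf

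We need the following consequence of the classification of finite simple
groups and of the bounds of Landazuri and Seitz~\cite{LS};
see~\cite[Ch.~5]{KL}.
\begin{itemize}
\item[$(*)$] If a nonabelian finite simple group $S$ has a faithful
complex projective representation of degree $m$, then either
$\log|\Aut S|\leq C\log^2m$, or $S=A_l$ with $12\leq l\leq m+1$ and
$|\Out S|=2$.
\end{itemize}
Indeed, a group of Lie type of rank $r$ over a field with $f$ elements
has $\log|\Aut S|\leq Cr^2\log f$ and $r\log f\leq C\log m$. The analysis
of primitive groups in the next proof follows the pattern
of~\cite{Co,Gn,GLLM}.

\begin{prop}\label{finite}
A subgroup $\Gamma\subset\U(m)$ that is finite modulo scalars has an
orbit in $\C P^{m-1}$ with at most $\exp(C\log^2m)$ points.
\end{prop}

\Pf Passing to $\U(1)\Gamma\cap\SU(m)$, we may assume that $\Gamma$ is
finite. Choose a nonzero subspace of least dimension whose translates are
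pairwise equal or orthogonal. At the cost of a factor $m$, we replace
$\C^m$ by this subspace and $\Gamma$ by the image of its stabilizer. By
minimality, every normal subgroup of $\Gamma$ now acts isotypically. In
particular, abelian normal subgroups lie in the group $Z$ of scalars of
$\Gamma$.

Let $L/Z=A\times S_1\times\cdots\times S_t$ be the socle of $\Gamma/Z$,
with $A$ abelian and the $S_i$ nonabelian simple. The preimages
$\hat A,\hat S_1,\ldots,\hat S_t$ commute with one another, as in
Lemma~\ref{alt}. The center of $\hat A$ is $Z$, so the commutator pairing
$A\times A\to Z$ is nondegenerate. An irreducible $L$-submodule therefore
has the form $U_0\otimes\cdots\otimes U_t$, where $\dim U_0=|A|^{1/2}$
and $S_i$ acts faithfully on $P(U_i)$. With $m_i=\dim U_i\geq2$ for
$i\geq1$, we get
\[ |A|\leq m^2,\qquad t\leq\log_2m,\qquad\sum_{i\geq1}\log^2m_i\leq\log^2m. \]
By $(*)$ and Lemma~\ref{alt}, $S_i$ has an orbit in $P(U_i)$ with at most
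$\exp(C\log^2m_i)$ points. Taking tensor products, we find an $L$-orbit
with at most $\exp(C\log^2m)$ points.

It remains to bound $|\Gamma:L|$. The centralizer of $L$ meets $L$ in
$Z$. It equals $Z$, since otherwise its image in $\Gamma/Z$ would contain
a minimal normal subgroup outside the socle. If $\gamma$ acts trivially
on $L/Z$, then $x\mapsto[\gamma,x]$ is a homomorphism $L/Z\to Z$. It
factors through $A$, so it equals $x\mapsto[a,x]$ for some $a\in\hat A$,
and then $\gamma\in aZ$. Hence $\Gamma/L$ embeds in $\Out(L/Z)$. Using
$|\Aut A|\leq|A|^{\log_2|A|}$ and $(*)$, we conclude that
\[ |\Gamma:L|\leq|\Aut A|\;t!\prod_i|\Out S_i|\leq\exp(C\log^2m). \]
\EPf

\section{Reduction to Weyl's formula}

Fix a maximal torus $T$ of $K^0$ and a system of positive roots. For a
weight $\mu$, let $W^\mu\subset V\otimes\C$ be the space of highest
weight vectors of weight $\mu$.

\begin{prop}\label{components}
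If $W^\lambda\neq0$, there is a unit vector $v\in W^\lambda$ such that
\[ H_j(v)\leq\exp(C\log^2N)\,D(j\lambda)\qquad\mbox{for all }j\geq1. \]
\end{prop}

\Pf Let $K_+$ be the subgroup of $K$ that normalizes $T$ and preserves
the positive roots. Then $K=K_+K^0$ and $K_+\cap K^0=T$. The group $K_+$
permutes the nonzero spaces $W^\mu$, of which there are at most $N$. The
stabilizer of $W^\lambda$ acts on it as a group that is finite modulo
scalars. By Proposition~\ref{finite}, some line $[v]$ in $W^\lambda$ has
a $K_+$-orbit with at most $\exp(C\log^2N)$ points. So $K[v]$ is a union
of at most that many translates of $K^0[v]$. Since $v^{\otimes j}$ is a
highest weight vector, its $K^0$-orbit spans a module of dimension
$D(j\lambda)$. \EPf

\subsection{Lower bounds for the diameter}

\begin{prop}\label{upper}
We have
\[ \frac1\kappa\leq C\,\frac{h\log^2N}N\qquad\mbox{and}\qquad
\frac1\kappa\leq C\,\frac{h+\sqrt N}N. \]
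\end{prop}

\Pf We may assume that $N$ is large. Take $\lambda$ and $v$ as in
Proposition~\ref{components}. Let $m$ be the number of positive roots
with $\ip\lambda\alpha\neq0$. By~(\ref{weyl}) and~(\ref{roots}),
$(1+1/(3h))^m\leq D(\lambda)\leq N$, so $m\leq3h\log_2N$. Also
$D(j\lambda)\leq j^mD(\lambda)$. Therefore
\begin{equation}\label{growth}
\log D(j\lambda)\leq Ch\log^2N\qquad\mbox{for }j\leq N.
\end{equation}
Put $j=\lceil h\log^2N\rceil$. If $j>N$, the first inequality is trivial.
Otherwise $\log H_j(v)\leq Cj$, and it follows from Lemma~\ref{hilbert}.

For the second inequality put $j=\lceil h+\sqrt N\,\rceil$; again we may
assume $j\leq N$. Write $D(j\lambda)=D(j\lambda')D(j\lambda'')$, where
$\lambda'$ comes from the factors that are large for $N$, and $\lambda''$
from the others. The argument for~(\ref{growth}) gives
\[ \log D(j\lambda'')\leq CN^{9/20}\log^2N\leq Cj. \]
By Lemma~\ref{large}, if $\lambda'\neq0$ then its highest weight vector
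$z$ has the form $a$ or $a\otimes b+a'\otimes b'$. Here $a,b,a',b'$ lie
in standard modules, which have dimension at most $2h$. The coordinates
of $(gz)^{\otimes j}$ are polynomials of degree at most $2j$ in the
coordinates of $ga,gb,ga',gb'$, of which there are at most $8h$. Hence
\[ D(j\lambda')\leq\binom{2j+8h}{2j}\leq2^{2j+8h}. \]
So $\log H_j(v)\leq Cj$, and Lemma~\ref{hilbert} applies again. \EPf

\subsection{An upper bound for the diameter}

\begin{prop}\label{lower}
For all unit vectors $v$, $w\in V$,
\[ \max_{g\in K}\ip{gv}w^2\geq\frac h{2N\log N}. \]
\end{prop}

\Pf For $h=1$ this follows from~(\ref{schur}). Otherwise let $L$ be the
product of the simple factors with dual Coxeter number $h$. It is normal
in $K$. Below, roots and weights refer to $L$. Let $\lambda\neq0$ be a
highest weight of maximal norm in $V\otimes\C$, and let $(Y_a)$ be an
orthonormal basis of the Lie algebra of $L$. The Casimir operator
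$-\sum Y_a^2$ is symmetric and commutes with $K$, so it is the scalar
$\ip\lambda{\lambda+2\rho}$.

Put $f(g)=\ip{gv}w$ and $M=\max|f|$. For a unit vector $Y$ in the Lie
algebra of $L$, the function $t\mapsto f(g\exp tY)$ is an exponential sum
with frequencies in $[-|\lambda|,|\lambda|]$. By Bernstein's inequality,
its derivative is bounded by $|\lambda|M$. Hence
$\sum_a\ip{gY_av}w^2\leq|\lambda|^2M^2$ for all $g$. Integrating over $K$
and using~(\ref{schur}), we get
\[ NM^2\geq\frac{\ip\lambda{\lambda+2\rho}}{|\lambda|^2}. \]
Let $\ell=\max_{\alpha>0}\ip\lambda\alpha$, so that
$\ell^2\leq2|\lambda|^2$. By~(\ref{roots}),
\[ \ip\lambda{2\rho}=\sum_{\alpha>0}\ip\lambda\alpha\geq
\frac{h|\lambda|^2}\ell, \]
and therefore $NM^2\geq1+h/\ell$. On the other hand, (\ref{weyl}) and the
concavity of the logarithm give
\[ \log N\geq\sum_{\alpha>0}\log\Bigl(1+\frac{\ip\lambda\alpha}h\Bigr)
\geq\frac{\ip\lambda{2\rho}}\ell\log\Bigl(1+\frac\ell h\Bigr)
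\geq\frac h2\cdot\frac\ell{h+\ell}. \]
Thus $1+h/\ell\geq h/(2\log N)$. \EPf

\section{The case of a large classical factor}

\subsection{Standard modules}

\begin{prop}\label{standard}
If $N$ is sufficiently large and $h\geq10\sqrt N$, then $V$ and $K$ have
the form described in Theorem~\ref{range}, and $\kappa=sk$ divides $N$.
\end{prop}

\Pf Let $K_1$ be a simple factor with dual Coxeter number $h$. It is
classical with $d\geq9\sqrt N$. Let $K_1,\ldots,K_s$ be its conjugates
under $K$, and let $L$ be their product. The normal subgroup $L$ fixes no
nonzero vector. Since $d^2/3>N$, Lemma~\ref{large} shows that every
irreducible $L$-submodule of $V\otimes\C$ is a standard module of a
single $K_i$. So $V=V_1\oplus\cdots\oplus V_s$, where $V_i$ is the space
of $d\times k$ matrices over $\F$. The group $K_i=\SO(d)$, $\SU(d)$ or
$\Sp(d)$ acts on $V_i$ by left multiplication, and trivially on the other
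summands. We have $N=esdk$, so $k<d$. Lemma~\ref{normal} gives
$\kappa\geq sk$.

For the reverse inequality, let $v=(v_i)$ and $w=(w_i)$ be unit vectors.
For $g=(g_i)\in L$ we have $\ip{gv}w=\sum_i\ip{g_i}{y_i}$, where
$y_i=w_iv_i^*$ is a $d\times d$ matrix of rank less than $d$. The unitary
factor in the polar decomposition of $y_i$ can therefore be taken in
$K_i$. Hence $\max_{g_i}\ip{g_i}{y_i}$ is the sum of the singular values
of $y_i$, which is at least $|y_i|$.

The $d\times d$ matrices over $\F$ form an irreducible real module of
$K_i\times K_i$, of dimension $ed^2$. Applying~(\ref{schur}) to the orbit
of the identity matrix, we see that $\ip{g_i}{y_i}^2$ has mean
$|y_i|^2/(ed)$. The functions $\ip{g_i}{y_i}$ are independent and have
mean zero, so
\[ \Bigl(\max_{g\in K}\ip{gv}w\Bigr)^2\geq\sum_i|y_i|^2
=ed\int_L\ip{gv}w^2\,dg. \]
Replace $v$ by $\gamma v$ and average over $\gamma\in K$. The left side
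does not change, and by~(\ref{schur}) the right side becomes
$ed/N=1/(sk)$. Thus $\kappa\leq sk$. \EPf

\subsection{Odd dimensions}

\begin{prop}\label{odd}
Let $N$ be odd and sufficiently large. If $K$ is nontransitive and
$h\geq N^{9/20}$, then $\kappa\geq m$ for some divisor $m>1$ of $N$.
\end{prop}

\Pf Apply Lemma~\ref{normal} to the product $L$ of the factors that are
large for~$N$. Here $e=1$ because $N$ is odd, and $u>1$ because $L$ is
connected and nontrivial. The number $s\min\{u,k\}$ divides $N$, so we
are done unless $s=k=1$. In that case $V\otimes\C$ is an irreducible,
self-dual $L$-module of odd dimension. It is not standard, since
$\SO(N)$ is transitive. By Lemma~\ref{large}, $V$ is one of the
following:
\begin{itemize}
\item[(a)] the real $d\times d'$ matrices, $d\geq d'$, acted on by
$\SO(d)\times\SO(d')$;
\item[(b)] the skew-Hermitian $d\times d$ matrices over $\R$ or $\Q$;
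\item[(c)] the traceless Hermitian $d\times d$ matrices over $\R$, $\C$
or $\Q$.
\end{itemize}
In (b) and (c), $L$ is the image of $\SO(d)$, $\SU(d)$ or $\Sp(d)$ acting
by conjugation.

The centralizer of $L$ in $\OO(N)$ is $\{\pm1\}$. The outer automorphisms
of $L$ are induced by transposition in~(a) when $d=d'$, and by
conjugation with $\OO(d)$ or by complex conjugation in~(b) and~(c). So
$K$ preserves singular values. In case~(c) it also preserves the spectrum
up to sign.

In case~(a), take $v$ of rank one and $w$ with $d'$ equal singular
values. By~(\ref{fan}), $\kappa\geq d'$, and $d'$ divides $N$.

In case~(b) over $\R$, take $v$ of rank two and $w$ with
$2\lfloor d/2\rfloor$ equal nonzero singular values. Then
$\kappa\geq\lfloor d/2\rfloor$, which divides $N=d(d-1)/2$. Over $\Q$,
take $v$ of rank one and $w=iI/\sqrt d$. Then $\kappa\geq d$, which
divides $N=d(2d+1)$.

In case~(c), $N=(d-1)(2+ed)/2$. Take $v=(P-I/d)/\sqrt{1-1/d}$, where $P$
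is a projection of rank one. Every $gv$ has the same form, up to sign.
Let $w$ be traceless with $2\lfloor d/2\rfloor$ nonzero eigenvalues of
equal modulus. Since $\ip Iw=0$, we obtain
$\kappa\geq2\lfloor d/2\rfloor(1-1/d)$. For even $d$ this number is
$d-1$, which divides $N$. For odd $d$ it is at least $(d-1)/2$, which
divides $N$. \EPf

\section{Estimates on arbitrary orbits}\label{arbitrary}

In this section $K$ need not be irreducible. For a compact group
$G\subset\U(W)$, let $\eta(G,W)$ be the infimum of the numbers $\eta$ for
which some probability measure $\nu$ on the unit sphere of $W$ satisfies
\[ \int\max_{g\in G}|\ip{gv}w|^2\,d\nu(w)\leq\eta|v|^2
\qquad\mbox{for all }v\in W. \]
Green~\cite[Theorem~1.8]{Gn} proved that
\begin{equation}\label{green}
\eta(G,W)\leq C/\log\dim W
\end{equation}
if $G$ is finite and $\dim W\geq2$. The same then holds if $G$ is finite
modulo scalars. The following rules adapt arguments from his paper.

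\begin{lem}\label{rules}
\begin{enumerate}
\item[(a)] Suppose that $G$ permutes the nonzero summands of an
orthogonal decomposition $W=W_1\oplus\cdots\oplus W_s$, and let $G_1$ be
the stabilizer of $W_1$. Then $\eta(G,W)\leq\eta(G_1,W_1)$. If $s\geq2$,
also $\eta(G,W)\leq C/\log s$.
\item[(b)] If $W=W_1\otimes W_2$ and $G\subset G_1\otimes\U(W_2)$, then
$\eta(G,W)\leq\eta(G_1,W_1)$.
\item[(c)] Let $W$ be a space of matrices whose singular values are
preserved by $G$, and let $R\geq4$. Suppose that for every power of two
$r\in[4,R]$, the space $W$ contains a matrix of rank $r$ with equal
nonzero singular values. Then $\eta(G,W)\leq C/\log R$.
\item[(d)] If $G'$ has index two in $G$, then $\eta(G,W)\leq2\eta(G',W)$.
\end{enumerate}
\end{lem}

\Pf Let $w\in W_1$, let $\pi$ be the projection to $W_1$, and let $g_i$
represent the cosets of $G_1$. Then
\[ \max_{g\in G}|\ip v{gw}|^2\leq\sum_i\max_{g\in G_1}|\ip{\pi g_i^{-1}v}{gw}|^2,
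\qquad\sum_i|\pi g_i^{-1}v|^2\leq|v|^2. \]
This proves the first part of~(a). Part~(d) is similar.

For~(b), fix a unit vector $b\in W_2$ and write $v=\sum v_i\otimes b_i$
in an orthonormal basis $(b_i)$ of $W_2$. By the Cauchy--Schwarz
inequality,
\[ \max_{g\in G}|\ip v{g(w_1\otimes b)}|^2\leq
\sum_i\max_{g\in G_1}|\ip{v_i}{gw_1}|^2. \]

For~(c), let $\nu$ be uniform on the given matrices, normalized. We have
$(\sum_{i\leq r}\sigma_i)^2\leq2\sqrt r\sum_{i\leq r}\sqrt i\,\sigma_i^2$.
Summing over the powers of two $r$ gives
\[ \sum_r\frac1r\Bigl(\sum_{i\leq r}\sigma_i\Bigr)^2\leq7\sum_i\sigma_i^2, \]
and~(c) follows from~(\ref{fan}). The second part of~(a) is proved in the
same way. There the $\sigma_i$ are the norms of the components of $v$ in
decreasing order, and $w$ has $r$ nonzero components of equal norm. \EPf

\begin{prop}\label{flat}
If $q=\dim X\geq2$, then $\eta(K,V\otimes\C)\leq C/\log q$.
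\end{prop}

\Pf We may assume that $q$ is large. Put $R=q^{1/7}$. Write each isotypic
component of $K^0$ in $V\otimes\C$ as $U\otimes M$, where $U$ is
irreducible and $K^0$ acts trivially on $M$. By Lemma~\ref{rules}(a) we
may assume that there are fewer than $R$ components.

The stabilizer of $U\otimes M$ in $K$ acts through a subgroup of
$G_1\otimes G_2$. Here $G_1$ is the normalizer in $\U(U)$ of the image of
$K^0$, and $G_2\subset\U(M)$ is finite modulo scalars. By
Lemma~\ref{rules}(a) and~(b),
\[ \eta(K,V\otimes\C)\leq\min\{\eta(G_1,U),\eta(G_2,M)\}. \]
In view of~(\ref{green}), we may assume that $\dim M<R$ for every
component.

Consider a component with $u=\dim U\geq R^2$. Let $L$ be the semisimple
part of the image of $K^0$ in $\U(U)$. It has $t\leq\log_2u$ simple
factors, and $G_1/\U(1)L$ embeds in $\Out L$, which has order at most
$6^tt!$. There are two cases.

1.~$\dim L\leq u^{19/20}$. Every element of $L$ is conjugate to $\exp Y$
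for some $Y$ in the fundamental alcove. The weights of $U$ are connected
by steps along roots, so the eigenvalues of $-iY$ lie in an interval of
length at most $2\pi u$. Their sum is zero, so $Y$ has operator norm at
most $2\pi u$. The exponential map is $1$-Lipschitz in this norm. Hence,
modulo scalars, every $G_1$-orbit in the unit sphere has a $1/u$-net with
at most
\[ n=6^tt!\,(1+4\pi u^2)^{\dim L} \]
points. For $w$ uniform on the unit sphere of $U$ and a unit vector $z$,
the mean of $|\ip zw|^{2j}$ is at most $(j/u)^j$. Taking
$j=\lceil\log n\rceil$, we see that the maximum of $|\ip zw|^2$ over the
net has mean at most $n^{1/j}j/u$. So
$\eta(G_1,U)\leq Cu^{-1/20}\log u$, which suffices.

2.~$\dim L>u^{19/20}$. The dimension of a simple group is at most a
constant times the square of its dual Coxeter number. So some simple
factor $L_1$ is large for $u$, and $d\geq\sqrt R$. By Lemma~\ref{large}
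there are at most two large factors. By Lemma~\ref{rules}(d) we may
replace $G_1$ by the normalizer of $L_1$ in it. Then $G_1$ preserves the
decomposition $U=U'\otimes U''$, where $U'$ is a standard or quadratic
module of $L_1$ and $L_1$ acts trivially on $U''$.

If $U'$ is quadratic, it is a space of symmetric, skew-symmetric or
general square matrices, cut out by at most one trace condition. The
normalizer of $L_1$ in $\U(U')$ is generated by $L_1$, the scalars, and
possibly $\OO(d)$ or transposition, so it preserves singular values.
Sums of $r$ diagonal entries $\pm1$, or of $r/2$ standard skew
$2\times2$ blocks with signs $\pm1$, provide the matrices required in
Lemma~\ref{rules}(c) for $4\leq r\leq d/2$. Parts~(b) and~(c) of that
lemma give $\eta(G_1,U)\leq C/\log R$. If $U'$ is standard and
$\dim U''\geq R$, the same bound follows from part~(c) applied to
$U'\otimes U''$.

It remains to exclude the situation in which every $U$ with
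$\dim U\geq R^2$ has the form $U'\otimes U''$, with $\dim U''<R$ and $U'$
a standard module of a simple factor $K_a$ of $K^0$. Note that
$\dim U'>R$. The components with $\dim U\geq R^2$ add up to the
complexification of a subspace $V'\subset V$ of codimension less than
$R^4$. By Lemma~\ref{small}, each of the factors $K_a$ acts trivially on
all the spaces $U''$. So $V'$ is a sum of spaces of $d_a\times k_a$
matrices, with $K_a$ acting only on its own summand and
$\sum k_a\leq R^3$.

The principal orbits of $K_a$ in its summand have codimension at most
$4k_a^2$. Indeed, for $k_a<d_a$ they are fibers of $x\mapsto x^*x$, and
for $k_a\geq d_a$ the whole summand has dimension at most $4k_a^2$.
Therefore $q<R^4+4R^6<R^7$, a contradiction. \EPf

\section{Conclusion}

\emph{Proof of Theorem~\ref{every}.} Combine the first inequality of
Proposition~\ref{upper} with Proposition~\ref{lower}. If $-1\in K$, the
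maximum of $\ip{gv}w$ equals the maximum of its absolute value. \EPf

\emph{Proof of Theorem~\ref{range}.} Since $\diam X<\pi/2$, the group $K$
is irreducible. If $N\geq C_0\kappa^2$, the second inequality of
Proposition~\ref{upper} gives $C(h+\sqrt N)\geq\sqrt{C_0N}$. For $C_0$
large enough, this forces $h\geq10\sqrt N$. Also $N\geq C_0$ is large, so
Proposition~\ref{standard} applies.

Conversely, let $m$ divide $N$. The orbit space of the wreath product of
$\OO(N/m)$ with the symmetric group on $m$ letters is the spherical
simplex $\{x_1\geq\cdots\geq x_m\geq0\}\subset S^{m-1}$. Its vertices
have inner products $\sqrt{i/j}$, $1\leq i\leq j\leq m$, so its diameter
is $\arccos(1/\sqrt m)$. \EPf

\emph{Proof of Theorem~\ref{least}.} The value $\arccos(1/\sqrt p)$ is
attained, by Theorem~\ref{range}. Let $N$ be composite, and suppose that
a nontransitive $K$ gives a smaller diameter. Then $K$ is irreducible and
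$1<\kappa<p\leq\sqrt N$. Since $\kappa$ cannot be a divisor of $N$,
Theorem~\ref{range} gives $N<C_0\kappa^2<C_0p^2$. For large $N$ this
implies $p>2$, so $N$ is odd. By Proposition~\ref{upper},
\[ h\geq\frac N{C\kappa\log^2N}\geq\frac{\sqrt N}{C\log^2N}\geq N^{9/20}. \]
Now Proposition~\ref{odd} yields $\kappa\geq p$, a contradiction.

Let $N$ be a large prime, and let $K$ be irreducible and nontransitive.
By Lemma~\ref{normal} with $L=K^0$, either $K^0$ is trivial, or it is
semisimple and acts irreducibly on $\C^N$. A theorem of
Gabber~\cite[Theorem~1.6]{Ka} states that an irreducible semisimple
subalgebra of $\mathfrak{sl}_N(\C)$, for $N>7$ prime, is isomorphic to
$\mathfrak{sl}_2$, $\mathfrak{so}_N$ or $\mathfrak{sl}_N$. Since $K$ is
real and nontransitive, $h\leq2$. Hence
$\cos(\diam X)\leq CN^{-1/2}\log N$ by Theorem~\ref{every}. The value
$N^{-1/2}$ occurs by Theorem~\ref{range}. \EPf

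\emph{Proof of Theorem~\ref{radius}.} Represent the $x_i$ by unit vectors
$v_i\in V$. By Proposition~\ref{flat}, there is a unit vector
$w\in V\otimes\C$ with
\[ \sum_{i=1}^k\max_{g\in K}|\ip{gv_i}w|^2\leq\frac{Ck}{\log q}. \]
The real or the imaginary part of $w$ has squared norm at least $1/2$.
After normalization, it represents a point $y\in X$ with
$\cos d(x_i,y)\leq C\sqrt{k/\log q}$ for all $i$. \EPf

\end{document}
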